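\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Large Dehn surgeries determine L-space knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dehn surgery, characterizing slopes, L-space knots, Reidemeister torsion, essential laminations.}

\begin{abstract}
We prove that every rational number $r\ge 8g$ is a characterizing slope for every L-space knot of genus $g\ge 1$. For $g\ge 2$ and integral $r$ we prove more: up to mirroring, the surgered manifold has no other description as a Dehn surgery on a knot in $S^3$. The proof recovers the genus from the jumps of the torsion between spin$^c$-structures, and then recovers the knot group with the help of an essential lamination.
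\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and results}
Following Ni and Zhang \cite{NZ}, a rational number $r$ is called a {\em characterizing slope} for a knot $K\subset S^3$ if every knot $K'$ with $S^3_r(K')\cong S^3_r(K)$, as oriented manifolds, is isotopic to $K$. All slopes are characterizing for the unknot \cite{KMOS} and for the trefoils \cite{OS3}. By work of Lackenby \cite{La} and Sorya \cite{So}, slopes with a sufficiently large denominator are characterizing for any given knot. Integral slopes behave differently: Baker and Motegi \cite{BM} showed that no integer is characterizing for the knot $8_6$.

We consider {\em L-space knots}, the knots with a positive surgery on which $\widehat{HF}$ has rank one in each spin$^c$-structure. For a positive torus knot of genus $g$, Ni and Zhang proved that all slopes beyond a bound of order $g^2$ are characterizing. McCoy \cite{Mc1} made the bound linear, and Ni \cite{Ni2} lowered it to $4g+4$. McCoy \cite{Mc2,Mc3} also showed that every L-space knot has infinitely many integral characterizing slopes. His arguments use hyperbolic Dehn filling, and the resulting thresholds depend on the geometry of the knot complement. They leave open whether a linear bound, or indeed any bound in terms of the genus alone, holds for all L-space knots. Our main result answers this question.

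\begin{theorem}\label{main}
Let $K$ be an L-space knot of genus $g\ge 1$. Then every rational number $r\ge 8g$ is a characterizing slope for $K$.
\end{theorem}

\begin{remark}
We do not claim that $8g$ is optimal. It cannot be replaced by $4g+1$, because $S^3_{21}(T_{2,11})\cong S^3_{21}(T_{4,5})$ \cite{NZ} and $T_{2,11}$ has genus $5$. We do not settle the range $4g+1<r<8g$.
\end{remark}

\begin{example}
For $k\ge 3$ the pretzel knot $P(-2,3,2k+1)$ is a hyperbolic L-space knot of genus $k+2$. It is therefore characterized by each slope $r\ge 8k+16$.
\end{example}

The starting point of the proof is an idea of Jabuka \cite{Ja}. He computes the rank of $\widehat{HF}(S^3_{p/q}(K))$ in each spin$^c$-structure, and observes that the {\em jumps} between consecutive spin$^c$-structures are confined to a window whose size is governed by the genus. On an L-space the ranks are constant, so we apply this idea to the torsion, and we take the jumps in the direction of the dual knot of a second surgery description. This recovers the genus, and shows that the two dual knots are homologous.

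We then show that they are homotopic, by means of a counting quasimorphism in the tradition of Brooks \cite{Br}. The principle that curves of small stable commutator length or small rational genus are special comes from \cite{Ca,CG}, and our way of weighting turns is akin to the recalibration of Boyer, Gordon and Hu \cite{BGH}. Finally we reconstruct the knot group. That step borrows ideas from projection complexes \cite{BBF}, rotating families \cite{DGO} and Dunwoody's tracks \cite{Du}; what we need of them is proved below.

\subsection{Unique surgery descriptions}
A manifold has a {\em unique surgery description} if it arises from only one pair consisting of a knot and a slope. Kegel and Schmalian \cite{KS} proved that a hyperbolic L-space knot has infinitely many integral surgeries with this property. We obtain all large integers, with an explicit bound and without assuming hyperbolicity. We write $-K$ for the mirror of $K$.

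\begin{theorem}\label{unique}
Let $K$ be an L-space knot of genus $g\ge 2$ and let $p\ge 8g$ be an integer. If $S^3_{r'}(K')$ is homeomorphic to $S^3_p(K)$, with either orientation, then $(K',r')$ is $(K,p)$ or $(-K,-p)$.
\end{theorem}

The Dehn surgery genera $g_{\mathbb Z}(Y)$ and $g_{\mathbb Q}(Y)$ studied in \cite{Ja} are the least genera of knots that yield $Y$ by an integral, respectively rational, surgery.

\begin{corollary}
With $K$ and $p$ as in Theorem \ref{unique}, both Dehn surgery genera of $S^3_p(K)$ equal $g$.
\end{corollary}

\begin{example}
Theorem \ref{unique} fails in genus one, since $S^3_9(T_{2,3})\cong -S^3_{9/2}(T_{2,3})$ \cite{Ma}. It also fails for some arbitrarily large non-integral slopes: for odd $v$, the $(2v+1)$-surgery on the $(2,v)$-cable of $K$ is $S^3_{(2v+1)/4}(K)$ \cite{Go}.
\end{example}

\section{Review of torsion and laminations}

\subsection{The torsion and its jumps}\label{torsion}
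Suppose that $S^3_{p/q}(J)$ is an L-space, with $p,q>0$ coprime. Then $p/q\ge 2g(J)-1$, and every positive slope satisfying this inequality gives an L-space \cite{OS2}. Normalize $\Delta_J$ to be a polynomial with constant term $1$. By \cite{OS1},
$$\frac{\Delta_J(T)}{1-T}=\sum_{s\in S_J}T^s$$
for a set $S_J$ of non-negative integers containing $0$. The positive integers missing from $S_J$ are its {\em gaps}. If $J$ is nontrivial, the largest gap is $2g(J)-1$ and the smallest is $1$ \cite{HW}. Moreover $J$ is fibered \cite{Gh,Ni1} and prime \cite{Kr}, it has $\tau(J)=g(J)$ \cite{OS1}, and its open book supports the tight contact structure \cite{He}.

Write $H=H_1(S^3_{p/q}(J))$ multiplicatively. Let $m$ be the class of the meridian and $t$ the class of the dual knot, oriented so that $m=t^q$. Let $\Sigma\in\mathbb Z[H]$ be the sum of all elements of $H$. The Reidemeister torsion of the surgery is
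\begin{equation}\label{tors}
\frac{\Delta_J(m)}{(1-m)(1-t)}\in\mathbb Q[H]/(\Sigma).
\end{equation}
It is a homeomorphism invariant up to multiplication by $\pm H$ \cite{Tu}, an ambiguity we denote by $\doteq$.

The formulae of \cite{Ja} are built from the numbers $\varphi_i(s)=\#\{n\in\mathbb Z \,|\, \lfloor (i+pn)/q\rfloor=s\}$, which satisfy $\sum_i\varphi_i(s)t^i=m^s(1-m)/(1-t)$. Thus, apart from a term independent of $J$, the coefficient of $t^i$ in a suitable normalization of \eqref{tors} is $\sum_s\varphi_i(s)v_s$, with $v_s$ the torsion coefficients of $J$. Passing to the jumps of these coefficients amounts to multiplying by $1-t$.

The jumps have the following description. For $0\le y<p$ set $A_J(y)=y+p$ if $y$ is congruent modulo $p$ to a gap, and $A_J(y)=y$ otherwise. Let $\mathcal A_J(T)=\sum_y A_J(y)T^y$. Since $\Delta_J=1-(1-T)\sum_{\text{gaps}}T^s$, and no two gaps are congruent modulo $p$,
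\begin{equation}\label{jump}
(1-m)\mathcal A_J(m)=\Sigma-p\,\Delta_J(m),\qquad 0\le A_J\le \min\{p+2g(J)-1,\ 2p-1\}.
\end{equation}

\subsection{The suspension lamination}\label{lam}
Let $K$ be an L-space knot of genus $g\ge 2$ that is not a torus knot, and let $Y=S^3_{p/q}(K)$ with $p/q\ge 8g$. Denote the dual knot by $c$. Put $\Gamma=\pi_1(S^3-K)$, $G=\pi_1(Y)$ and $N=\ker(\Gamma\to G)$.

Give the open fiber $F$ of $K$ a complete hyperbolic metric of area $(4g-2)\pi$. Consider the piece of the Nielsen--Thurston decomposition of the monodromy that contains the cusp. If it is pseudo-Anosov, let $\Lambda$ be its stable geodesic lamination. Otherwise, as $K$ is prime and not a torus knot, the piece is periodic and suspends to a cable space. We choose the metric to be invariant on the piece. The quotient orbifold has one cusp, one geodesic boundary circle and one cone point. Take the geodesic that cuts off a monogon around the cusp, with both ends spiraling in the same direction onto the boundary. (If the cone point has order $2$, this geodesic runs to it and back.) In this case let $\Lambda$ be the closure of its preimage in $F$.

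In both cases a representative of the monodromy preserves $\Lambda$, and the component of $F-\Lambda$ containing the cusp is a once-punctured ideal $P$-gon. Its area is $P\pi$, so $1\le P\le 4g-2$.

The universal cover of $S^3-K$ is $\mathbb H^2\times\mathbb R$. The group $\Gamma$ acts on $\mathbb H^2$ through lifts of powers of the monodromy, preserving the lift of $\Lambda$. It acts transitively on the set $Z$ of parabolic fixed points of $\pi_1(F)$, which we call {\em cusps}, and their stabilizers are the peripheral subgroups. Each $z\in Z$ has a complementary region $R_z$, whose sides we number counterclockwise by consecutive integers.

The longitude at $z$ shifts these sides by $\pm P$. The meridian shifts them by an integer $j$, where $\pm j/P$ is the fractional Dehn twist coefficient. We have $j\ne0$. In the pseudo-Anosov case this holds because the open book is tight \cite{HKM,KR}. In the cable case it holds because the Seifert fiber, whose shift is zero, is not the meridian. Consequently the surgery slope shifts the sides by
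\begin{equation}\label{kappa}
\kappa=|pj\pm qP|\ge p-(4g-2)q\ge (4g+2)q.
\end{equation}
Let $\alpha_z$ be the element that represents the surgery slope at $z$ and has shift $+\kappa$. These elements are conjugate to each other and generate $N$.

Suspend $\Lambda$ to a lamination of $Y$. One complementary region is an ideal $\kappa$-gon bundle with core $c$. The others are mapping tori of hyperbolic surfaces with geodesic boundary. All of them are irreducible, with incompressible and end-incompressible boundary. There are no sphere leaves. A torus leaf occurs only in the cable case, and it separates a nontrivial knot exterior from a Seifert space with two exceptional fibers. So the lamination is essential.

By Gabai and Oertel \cite{GO}, its complementary regions are $\pi_1$-injective, and its leaves lift to properly embedded separating planes in the universal cover $\tilde Y$. Furthermore, an {\em efficient} arc in $\tilde Y$ meets each leaf at most once. Here a transverse arc is efficient if it never leaves a complementary region through the side by which it entered.

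Let $C=N\backslash Z$ be the set of lifts of $c$ to $\tilde Y$, and write $z\mapsto\bar z$ for the projection $Z\to C$. Each $z\in C$ lies in a complementary region $R_z\subset\tilde Y$ whose sides are numbered by $\mathbb Z/\kappa\mathbb Z$. As $c$ has infinite order, the stabilizer in $N$ of $z\in Z$ is $\langle\alpha_z\rangle$. Hence {\em $N$ acts freely on ordered pairs of distinct cusps}.

\subsection{Sectors and angles}
Let $X$ stand for either $Z$ or $C$. The {\em sectors} of $z\in X$ are the components of the complement of $R_z$, one behind each side. For $z'\ne z$, the sector of $z$ containing $R_{z'}$ is said to {\em face} $z'$.

\begin{definition}
A {\em site} is a choice of one sector at each $z\in X$ such that
\begin{equation}\label{nest}
\text{for $z\ne z'$, the choice at $z$ faces $z'$ or the choice at $z'$ faces $z$.}
\end{equation}
\end{definition}

A point outside all the regions $R_z$ defines a site, by choosing the sectors that contain it. An element $x\in X$ similarly defines a choice satisfying \eqref{nest} at all $z\ne x$.

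For sites or elements $x,y\ne z$, the {\em angle} $\angle_z(x,y)$ is the number of the sector of $y$ minus the number of the sector of $x$. It lies in $\mathbb Z$ or $\mathbb Z/\kappa\mathbb Z$, and is invariant under $\Gamma$ or $G$ respectively. We say that $z$ {\em separates} $x$ and $y$ if the angle is nonzero, and we call the angle {\em large} if it is not $0$ or $\pm1$. Finally, $z$ is a {\em center} of a triple if the members of the triple other than $z$ lie in pairwise different sectors of $z$.

\begin{lemma}\label{basic}
Let $x,y$ be distinct sites or elements of $X$.
\begin{itemize}
\item[(i)] A triple of distinct sites or elements has at most one center.
\item[(ii)] If $z'$ separates $x$ and $y$, then at any $z\ne z'$ it shares a sector with $x$ or with $y$.
\item[(iii)] If $z$ separates $x$ and $y$, then the nonzero angles of $(x,y)$ are those of $(x,z)$, the one at $z$, and those of $(z,y)$.
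\item[(iv)] If $X=Z$, and each of $x,y$ is a cusp or a point of $\mathbb H^2$ outside the regions, then $(x,y)$ has finitely many large angles.
\end{itemize}
\end{lemma}

\begin{proof}
Given $z\ne z'$, condition \eqref{nest} places each member of a triple in the sector of $z$ facing $z'$ or in the sector of $z'$ facing $z$. Two members lie in the same one, proving (i). In (ii), one of $x,y$ is outside the sector of $z'$ facing $z$, and so lies in the sector of $z$ facing $z'$.

For (iii), an element $z'$ separating both $(x,z)$ and $(z,y)$ would force $x$ and $y$ into the sector of $z$ facing $z'$. Also, by (i), $x$ does not separate $(z,y)$ and $y$ does not separate $(x,z)$. The claim follows from additivity of angles.

For (iv), the geodesic from $x$ to $y$ has finite length outside the regions of its endpoints, while the distance between non-adjacent sides of a region has a positive lower bound.
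\end{proof}

The elements separating $x$ and $y$ are linearly ordered by inclusion of their sectors containing $y$.

\section{Proofs}
We recover in turn the homology class of the dual knot, its homotopy class, and the knot group. Theorems \ref{main} and \ref{unique} are deduced in Section \ref{end}.

\subsection{The genus and the homology class of the dual knot}

\begin{proposition}\label{homology}
Let $K$ be an L-space knot of genus $g\ge2$ and let $r=p/q\ge 8g$. Suppose that $S^3_{p/q'}(K')$ is homeomorphic to $S^3_{p/q}(K)$, where $q'>0$ and either $q=1$ or $q'=q$. Then $q'=q$ and $\Delta_{K'}=\Delta_K$. The homeomorphism preserves orientation, and it matches the homology classes of the dual knots up to sign.
\end{proposition}

\begin{proof}
Section \ref{torsion} applies to both knots. Let $g'=g(K')$, and use the homeomorphism to regard $m,t,m',t'$ as elements of one group $H$. Orient $K'$ so that $t'=t^u$ with $0<u<p/2$. The linking form gives
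\begin{equation}\label{link}
u^2q'\equiv\epsilon q \pmod p,
\end{equation}
where $\epsilon=\pm1$ is the degree of the homeomorphism. The torsion gives
\begin{equation}\label{same}
\frac{\Delta_K(m)}{(1-m)(1-t)}\doteq\frac{\Delta_{K'}(m')}{(1-m')(1-t')}.
\end{equation}
We shall use twice that elements of $\mathbb Z[H]$ with augmentation $1$ that are related by $\doteq$ differ by a factor from $H$. Indeed, $1=\pm1+kp$ forces the plus sign and $k=0$.

Multiply \eqref{same} by $p(1-m)(1-t')$ and apply \eqref{jump} to $K'$. We obtain integers $a_i$, $i\in\mathbb Z/p\mathbb Z$, which up to order and a common sign are the values of $A_{K'}$, such that
\begin{equation}\label{second}
a_i-a_{i-q}=pk_i-u,\quad\text{where}\quad \sum_i k_it^i=\Delta_K(t^q)(1+t+\dots+t^{u-1}).
\end{equation}
The constant $-u$ is found by summing over $i$. Let $\omega=\max a_i-\min a_i$. By \eqref{jump}, we have $\omega<2p$ and $\omega\le p+2g'-1\le p+p/q'$.

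The $k_i$ vanish for $2gq+u\le i<p$. Going through this range in steps of $q$, we see $a_i$ drop by $u$ at least $(p-2gq-u)/q$ times in a row. Since $2gq\le p/4$,
\begin{equation}\label{window}
u\left(\tfrac34p-u\right)\le q\omega.
\end{equation}
The left-hand side is concave in $u$ and equals $p^2/8$ at $u=p/2$. We claim that $u=1$.

\vskip1mm
\noindent{\bf Case 1: $\mathbf{q=1}$.} Here $p\ge16$. If $u\ge4$, the left-hand side of \eqref{window} is at least $\min\{3p-16,\,p^2/8\}\ge 2p>\omega$. If $u=3$, then \eqref{link} gives $q'\ge2$, and \eqref{window} gives $p\le12$. If $u=2$, then $p$ is odd, \eqref{link} gives $q'\ge4$, and \eqref{window} gives $p\le16$. Each of these is a contradiction.

\vskip1mm
\noindent{\bf Case 2: $\mathbf{q'=q\ge2}$.} Here $p>16q$ and $q\omega\le p(q+1)<p^2/8$. Suppose $u>1$. Then $u^2\ge p-1\ge16q$ by \eqref{link}, so $u\ge 6$ if $q=2$, and $u\ge7$ if $q=3$. The left-hand side of \eqref{window} exceeds $p(q+1)$ at $u=6$ if $q=2$, at $u=7$ if $q=3$, and at $u=2q$ if $q\ge4$. By concavity, $q\ge 4$ and $u<2q$. Together with $u^2\ge16q$ this gives $q\ge5$ and $u\ge9$.

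If $u=q$, then $t'=m$ and $m'=t^{\pm1}$, so $\Delta_K(t^q)$ and $\Delta_{K'}(t)$ differ by a factor from $H$. The first has several terms, no two of them adjacent modulo $p$. The second has degree less than $p$, and either equals $1$ or has two adjacent terms. This is impossible.

Thus $q$ does not divide $u$. By \eqref{second}, $a_i-a_{i-1}\equiv b\pmod p$ for all $i$, where $|b|\le p/2$ and $bq\equiv-u\pmod p$. It follows that $|b|\ge(p-u)/q>r-2$. For $0\le i<\min\{u,q\}$ we have $k_i=1$, and so $a_i=a_{i-q}+p-u$. These $a_i$ lie in an interval of length $\omega-p+u\le r+u<p/2$, so their consecutive differences all equal $b$. As $\min\{u,q\}>u/2$, we get
$$(u/2-1)(r-2)<r+u.$$
Hence $u<4(r-1)/(r-4)\le5$, a contradiction.

\vskip1mm
We now know that $t'=t$, and by \eqref{link} that $m'=m^{\pm1}$. By \eqref{same} and the symmetry of the Alexander polynomial, $\Delta_{K'}(m)$ and $\Delta_K(m)$ differ by a factor from $H$. By \eqref{jump}, the set of values of $A_{K'}$ is a translate of that of $A_K$. In particular $\omega=p+2g-1$, so $g'\ge g\ge2$ and $q'\le p/3$. In both cases \eqref{link} now gives $q'=q$ and $\epsilon=1$.

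Adding non-negative multiples of $p$ to the values of $A_K$ produces $S_K$. If $2g'-1<p$, the same is true for $K'$. Then $S_{K'}$ is a translate of $S_K$, and hence equal to it. If $2g'-1=p$, the set produced is $(S_{K'}\cup\{p\})-\{0\}$. In that event the symmetrized Alexander polynomials of $K'$ and $K$ differ by
$$(T^{1/2}-T^{-1/2})(T^{p/2}-T^{-p/2}),$$
so their second derivatives at $1$ differ by $2p$. But these second derivatives agree, by the surgery formula of Boyer and Lines \cite{BL}.
\end{proof}

\subsection{Straight pairs}
We return to the setting of Section \ref{lam}. A pair of distinct cusps is {\em straight} if none of its angles is a nonzero multiple of $\kappa$.

\begin{lemma}\label{straight}
Let $(x,y)$ be straight. Then $\bar x\ne\bar y$, and the sector of $\bar x$ facing $\bar y$ corresponds to the sector of $x$ facing $y$. The projection is a bijection from the cusps separating $x$ and $y$ to the elements of $C$ separating $\bar x$ and $\bar y$, and it preserves angles modulo $\kappa$.
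\end{lemma}

\begin{proof}
The covering map from $\mathbb H^2\times\mathbb R$ to the complement in $\tilde Y$ of the lifts of $c$ identifies two sides of $R_z\times\mathbb R$ exactly when their numbers are congruent modulo $\kappa$. It identifies no sides of any other complementary region. Hence the geodesic from $x$ to $y$ projects to an efficient arc. This arc meets each leaf at most once, and all the claims follow.
\end{proof}

\begin{lemma}\label{lifts}
\begin{itemize}
\item[(i)] Let $o$ be a cusp, or a site for $Z$, such that $(o,y)$ has finitely many large angles for every cusp $y$. Then each element of $C$, other than $\bar o$ if $o$ is a cusp, has a lift $y$ for which all angles of $(o,y)$ lie in $(-\kappa/2,\kappa/2]$. If $o$ is a site, this lift is unique.
\item[(ii)] A pair of distinct elements of $C$ has finitely many large angles.
\item[(iii)] Given such a pair, choose an integer representative for each of its angles, using $0,\pm1$ for those that are not large. Then the pair lifts to a straight pair with these angles, uniquely up to the action of $N$.
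\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose a lift $y$ minimizing $\ell(o,y)=\sum_z\max\{|\angle_z(o,y)|-1,0\}$. If $z$ separates $o$ and $y$, Lemma \ref{basic}(iii) gives
$$\ell(o,y)=\ell(o,z)+\ell(z,y)+|\angle_z(o,y)|-1.$$
Replacing $y$ by $\alpha_z^ky$ adds $k\kappa$ to the angle at $z$. If the new angle is nonzero, the list of the other nonzero angles is unchanged. If it is zero, then $\ell(o,\alpha_z^ky)\le\ell(o,z)+\ell(z,y)+1$ by Lemma \ref{basic}(i). Minimality therefore puts all angles in $[-\kappa/2,\kappa/2]$, and finitely many such moves remove the value $-\kappa/2$. If $o$ is a site, two distinct lifts with this property would form a straight pair, contrary to Lemma \ref{straight}.

(ii) This follows from (i), Lemma \ref{basic}(iv) and Lemma \ref{straight}.

(iii) For existence, start from (i) and adjust the large angles by the same moves. For uniqueness, consider two such lifts $(x,y_1)$ and $(x,y_2)$. By Lemma \ref{straight} we can apply a power of $\alpha_x$ to arrange that $\angle_x(y_1,y_2)=0$. If $y_1\ne y_2$, the pair $(y_1,y_2)$ is not straight. So $\angle_z(x,y_2)-\angle_z(x,y_1)$ is a nonzero multiple of $\kappa$ for some $z$. By straightness neither term is zero. Both then equal the integer chosen at $\bar z$, a contradiction.
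\end{proof}

\begin{lemma}\label{simple}
\begin{itemize}
\item[(i)] The ends of a lift of an essential simple proper arc in $F$ have distinct images in $C$.
\item[(ii)] An element $a\in\pi_1(F)$ represented by a simple closed geodesic fixes no element of $C$.
\item[(iii)] The longitude at $z$ moves every sector of $\bar z$, and so fixes no other element of $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (iii) holds because $0<P\le\kappa-4$. A geodesic that crosses $R_z$ with an angle of absolute value greater than $P$ intersects its translate under the longitude at $z$. So lifts of simple geodesics have all their angles in $[-P,P]$, and (i) follows from Lemma \ref{straight}.

For (ii), suppose that $a$ fixes $z\in C$. Assume first that the axis of $a$ crosses some $R_w$ with a large angle. Its image in $\tilde Y$ is efficient, and crosses the regions of the distinct elements $w_i=a^i\bar w$ in order, each with a large angle. By \eqref{nest}, $z$ lies in the exit sector of $w_0$ or in the entry sector of $w_1$. After inverting $a$ if necessary, invariance puts $z$ in the exit sector of every $w_i$. Then $(w_0,z)$ has infinitely many large angles, contrary to Lemma \ref{lifts}(ii).

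Assume now that the axis has no large angle. Define a site $o$ by choosing at each cusp the sector that contains a forward ray of the axis. It is fixed by $a$. Let $x$ be a point of the axis outside the regions. The pair $(o,x)$ has no large angle, so by Lemma \ref{basic}(i) and (iv), $o$ satisfies the hypothesis of Lemma \ref{lifts}(i). The unique lift of $z$ given there is a cusp fixed by $a$. This is impossible, since $a$ is a hyperbolic element of $\pi_1(F)$.
\end{proof}

\subsection{The homotopy class of the dual knot}

\begin{proposition}\label{homotopy}
Let $\eta\in G$ be homologous to $c$, and suppose that $\eta^p$ is a product of $g$ commutators. Then $\eta$ is conjugate to a power of $c$.
\end{proposition}

\begin{proof}
Suppose not, so that $\eta$ fixes no element of $C$.

\vskip1mm
\noindent{\bf Step 1: $\eta$ fixes a site $\xi$.}
At each $z\in C$ choose the sector facing $\eta z$. This choice is $\eta$-invariant, so we are done if it satisfies \eqref{nest}. Otherwise there are $z\ne z'$ with $\eta z\notin W$ and $\eta z'\notin W'$, where $W$ is the sector of $z$ facing $z'$ and $W'$ is the sector of $z'$ facing $z$. By \eqref{nest}, $\eta z'\in W$. The connected set $W\cup R_z$ misses $R_{\eta z}$ and contains $\eta z'$, so it lies in $\eta W$.

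Put $z_i=\eta^{-i}z$ and $W_i=\eta^{-i}W$, so that $W_i\supset W_{i+1}\cup R_{z_{i+1}}$. For each $y\in C$, the sector of $y$ facing $z_i$ is independent of $i$ for large $i$. Indeed, if $R_y$ misses some $W_i$, this follows from the connectedness of $W_i$. If $R_y$ lies in every $W_i$, it follows from the connectedness of their complements. The limiting choice is an $\eta$-invariant site.

\vskip1mm
\noindent{\bf Step 2: A weight function.}
Let $s=4gq$, so that $s\le\kappa-2$ by \eqref{kappa}. Pick an irrational $\beta\in(\frac12-\frac1\kappa,\frac12)$ and put $\theta=(s+2\beta)/\kappa$. For $0<i<\kappa$ let $f(i)$ be the integer nearest to $\theta i-\beta$. There are no ties: this number is irrational unless $i=\kappa/2$, when it is the integer $s/2$. Set $f(0)=0$ and extend to $\mathbb Z$ by $f(i+\kappa)=f(i)+s$.

Since $f(\kappa-i)=s-f(i)$, the function $f$ is odd. Since $|\theta-\beta|<\frac12$, we have $f(\pm1)=0$. The quantity
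$$f(i+i')-f(i)-f(i')$$
depends only on the residues of $i,i'$ modulo $\kappa$, and vanishes if $\kappa$ divides one of $i,i',i+i'$. It always lies in $\{0,\pm1\}$. To check this in the remaining cases we may assume, after a change of sign, that $i,i'>0$ and $i+i'<\kappa$. It is then an integer at distance less than $\frac32$ from $\beta$.

For sites $\xi_0,\xi_1,\xi_2$ define
$$\varepsilon(\xi_0,\xi_1,\xi_2)=\sum_{z\in C}\big(f(i_2-i_0)-f(i_1-i_0)-f(i_2-i_1)\big),$$
where $i_k$ is any integer representing the sector of $\xi_k$ at $z$. Only a center can contribute, so $|\varepsilon|\le1$.

\vskip1mm
\noindent{\bf Step 3: A quasimorphism.}
For $z\in C$, map $\tilde Y-z$ to $\mathbb R/\kappa\mathbb Z$ by sending the $i$-th sector to $i$ and using an angular coordinate on $R_z-z$. For a path that avoids the lifts of $c$ and has its ends on the lamination, let $J_z\in\mathbb Z$ be the total change of this map along the path.

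Fix a point of the lifted lamination in $\mathbb H^2\times\mathbb R$, with image $x\in\tilde Y$. For $\gamma\in\Gamma$, join this point to its $\gamma$-translate and project the path to $\tilde Y$. This defines integers $J_z(\gamma)$.

Only finitely many of them have absolute value at least $2$. To see this, choose the path to be a geodesic of $\mathbb H^2$ followed by a segment in a leaf. By Lemma \ref{basic}(iv), cut the geodesic into finitely many pieces, each of which either crosses a single region or has no large angle. Pieces of the second kind are efficient or lie in a leaf, so the claim holds for each piece. By Lemma \ref{basic}(i), it survives concatenation.

We may therefore define $U(\gamma)=\sum_{z\in C}f(J_z(\gamma))$, and
$$U(\gamma\gamma')-U(\gamma)-U(\gamma')=\varepsilon(x,\gamma x,\gamma\gamma'x).$$
Move the base point to $\xi$ by setting $V(\gamma)=U(\gamma)+\varepsilon(\xi,x,\gamma x)-\varepsilon(\xi,\gamma\xi,\gamma x)$. Expanding at each $z$ gives
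$$V(\gamma\gamma')-V(\gamma)-V(\gamma')=\varepsilon(\xi,\gamma\xi,\gamma\gamma'\xi).$$
So $V$ is integer valued, has defect at most $1$, satisfies $V(\gamma^{-1})=-V(\gamma)$, and is additive on the stabilizer of $\xi$. In particular $|V|\le4g-1$ on a product of $g$ commutators.

Let $\mathrm{ab}:\Gamma\to\mathbb Z$ be the abelianization. For $\nu\in N$, each $J_z(\nu)$ is a multiple of $\kappa$. The homomorphism $\nu\mapsto\sum_zJ_z(\nu)/\kappa$ takes the value $1$ on each of the generators $\alpha_w$, and so equals $\pm\mathrm{ab}/p$. It follows that
$$V(\nu\gamma)=V(\gamma)\pm s\cdot\mathrm{ab}(\nu)/p.$$

\vskip1mm
\noindent{\bf Step 4: Conclusion.}
Lift $\eta$ to $\gamma\in\Gamma$. Then $q\cdot\mathrm{ab}(\gamma)\equiv\pm1\pmod p$. For some $\nu\in N$ the element $\nu\gamma^p$ is a product of $g$ commutators, and so $\mathrm{ab}(\nu)=-p\cdot\mathrm{ab}(\gamma)$. Hence
$$V(\nu\gamma^p)=pV(\gamma)\pm4gq\cdot\mathrm{ab}(\gamma)\equiv\pm4g\pmod p.$$
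As $p\ge8g$, this contradicts $|V(\nu\gamma^p)|\le4g-1$.
\end{proof}

\subsection{The knot group}
Let $K'$ be a second L-space knot of genus $g$, not a torus knot, with $S^3_{p/q}(K')=Y$. Objects associated with $K'$ carry a prime. In this section we assume that $\langle c'\rangle=\langle c\rangle$ in $G$. This identifies $C'$ with $C$ as $G$-sets, and gives a map $Z'\to C$. Sectors and angles will always be those defined by $K$.

A {\em developing map} is a lift $D:Z'\to Z$ of the map $Z'\to C$ that is equivariant for some homomorphism $\pi_1(F')\to\Gamma$ lifting $\pi_1(F')\to G$.

Fix a geodesic ideal triangulation of $F'$. It has $4g-2$ triangles, and lifts to a triangulation $\mathcal T$ with vertex set $Z'$. Let $d:Z'\to X$ be either the map to $C$ or a developing map, and call $d(v)$ the {\em label} of $v$. By Lemma \ref{simple}(i) for $K'$, each triangle has three distinct labels.

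For $z\in X$, an edge is {\em $z$-large} if its labels differ from $z$ and have a large angle at $z$. A {\em $z$-cluster} is a maximal collection of two or more triangles connected across $z$-large edges. A triangle of the cluster is a {\em root} if one of its labels is $z$, and it is {\em central} if $z$ is the center of its labels.

\begin{lemma}\label{cluster}
Every cluster is finite. It has at most one root and at most $4g-2$ central triangles.
\end{lemma}

\begin{proof}
On each edge place one mark for every $z$ for which the edge is $z$-large, in the linear order of the separating elements. There are finitely many marks on each edge. In each triangle join the marks belonging to the same $z$ by an arc or a tripod, and join a mark of $z$ to the opposite vertex if that vertex has label $z$.

These graphs can be drawn disjointly. Indeed, the points joined for $z$ cut the boundary of the triangle into arcs. By Lemma \ref{basic}(ii), marks and labels on different arcs lie in different sectors of $z$. So the points joined for any other $z'$ all lie on one arc.

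Drawing equivariantly, we obtain a finite embedded graph in $F'$, some of whose edges run into the puncture. The components of its lift correspond to the clusters.

Suppose that the graph contains a cycle. This is a simple closed curve that never backtracks across an edge of the triangulation. It represents a nontrivial element of $\pi_1(F')$ that fixes the corresponding $z$. By Lemma \ref{simple}(ii) for $K'$, it is the longitude at some $v\in Z'$, and the lifted curve crosses only edges ending at $v$. The longitudes of $K$ and $K'$ both represent $c^{\pm p}$ in $G$. So by Lemma \ref{simple}(iii) our element moves every sector of $d(v)$, which forces $z=d(v)$. But then no edge at $v$ is $z$-large, a contradiction.

The components of the graph are therefore finite trees. Two roots in one cluster would give an essential simple arc whose ends have the same label, contrary to Lemma \ref{simple}(i) for $K'$. Finally, an element of $\pi_1(F')$ carrying one central triangle of a $z$-cluster to another fixes $z$, by Lemma \ref{basic}(i). It then preserves a finite cluster, and so is trivial.
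\end{proof}

Let $e$ be a $z$-large edge. It divides its cluster into two polygons, at least one of which contains no root. The angle of $e$ at $z$ is the sum of the angles of the remaining sides of that polygon, suitably oriented. Each of these is $0$ or $\pm1$.

A triangle of the polygon has three nonzero angles at $z$ if it is central, and two otherwise. So if the polygon has $k$ central triangles, the sum has exactly $k+1$ nonzero terms. Let $\hat\angle_z(e)$ be the value of the sum in $\mathbb Z$. Then
\begin{equation}\label{small}
|\hat\angle_z(e)|\le4g-1\le\kappa-3.
\end{equation}
If neither polygon has a root, the two sums are congruent modulo $\kappa$ and differ by at most $4g<\kappa$, so they agree. For an edge whose angle at $z$ is not large, let $\hat\angle_z(e)\in\{0,\pm1\}$ be that angle.

By construction, $\hat\angle_z$ sums to zero around each triangle that has no label equal to $z$. It is the only integer lift of the angles with this property that takes values in $\{0,\pm1\}$ on edges that are not $z$-large. If $X=Z$, it is simply the angle.

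\begin{lemma}\label{develop}
Developing maps exist, and any two differ by the action of a unique element of $N$.
\end{lemma}

\begin{proof}
Use the integers $\hat\angle$ obtained from the map $Z'\to C$. By Lemma \ref{lifts}(iii), the labels of each edge lift to a straight pair with these angles, uniquely up to $N$. Call such a pair {\em preferred}.

Consider a triangle with labels $\bar x,\bar y,\bar w$. Choose preferred pairs $(x,y)$ and $(x,w)$. After applying a power of $\alpha_x$ to $w$, we may assume that $\angle_x(y,w)=\hat\angle_{\bar x}(\bar y,\bar w)$. We claim that $(y,w)$ is preferred. For $z\ne x,y,w$ we have
$$\angle_z(y,w)=\angle_z(x,w)-\angle_z(x,y).$$
If both terms on the right are nonzero, this equals $\hat\angle_{\bar z}(\bar y,\bar w)$. If exactly one is nonzero, it is not a multiple of $\kappa$. Thus $(y,w)$ is straight. In the second case Lemma \ref{straight} now shows that $\bar z$ is not a label of the triangle, and that the vanishing term also vanishes in $C$. So again $\angle_z(y,w)=\hat\angle_{\bar z}(\bar y,\bar w)$, proving the claim.

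The dual graph of $\mathcal T$ is a tree, and $N$ acts freely on pairs of distinct cusps. Lifting one triangle after another, we obtain a map $D:Z'\to Z$ that takes all edges to preferred pairs, and gives the opposite edge the angle $\hat\angle$ at each vertex of each triangle. These properties determine $D$ up to a unique element of $N$.

Let $\gamma\in\pi_1(F')$, and let $\tilde\gamma\in\Gamma$ have the same image in $G$. Then $\tilde\gamma^{-1}D\gamma$ has the same properties. So $D\gamma=\tilde\gamma D$ for exactly one choice of $\tilde\gamma$, and $D$ is a developing map.

Conversely, take any developing map. By \eqref{small} with $X=Z$, it takes edges to straight pairs, and their large angles remain large modulo $\kappa$. By Lemma \ref{straight}, a given $\bar z\in C$ has at most one lift separating the ends of each edge. Consider a triangle with no label over $\bar z$. A lift of $\bar z$ that separates one of its edges separates at least two, so only one lift is involved. The resulting integer lifts of the angles at $\bar z$ therefore sum to zero around the triangle, and so they equal $\hat\angle_{\bar z}$. Hence the given map has the properties that determine $D$.
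\end{proof}

\begin{proposition}\label{group}
Under the assumptions of this section, $K'$ is isotopic to $K$.
\end{proposition}

\begin{proof}
Let $D$ be a developing map. Let $\gamma\in\Gamma'$, and let $\tilde\gamma\in\Gamma$ have the same image in $G$. Since $\pi_1(F')$ is normal in $\Gamma'$, the map $\tilde\gamma^{-1}D\gamma$ is also a developing map. By Lemma \ref{develop}, exactly one choice $\tilde\gamma=\Theta(\gamma)$ satisfies $D\gamma=\Theta(\gamma)D$. This defines a homomorphism $\Theta:\Gamma'\to\Gamma$ that takes peripheral subgroups into peripheral subgroups.

Exchanging the knots gives $D'$ and $\Theta'$. Both $DD'$ and the identity are developing maps for the pair $(K,K)$, so $DD'$ is the action of some $\nu\in N$. As $N$ acts faithfully on $Z$, the composite $\Theta\Theta'$ is conjugation by $\nu$. Likewise $\Theta'\Theta$ is an inner automorphism.

Thus $\Theta$ is an isomorphism preserving the peripheral structure. By Waldhausen \cite{Wa} the knot exteriors are homeomorphic, and by Gordon and Luecke \cite{GL}, $K'$ is $K$ or $-K$. The latter is impossible, because $\tau(K')=\tau(K)=g>0$.
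\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{unique}}\label{end}
Let $S^3_r(K')\cong S^3_r(K)=Y$ with $r=p/q\ge8g$. If $g=1$, then $K$ is a trefoil \cite{Gh} and the result is in \cite{OS3}. So let $g\ge2$. By Proposition \ref{homology}, $K'$ is an L-space knot of genus $g$, and the dual knots can be oriented to be homologous.

If either knot is a torus knot, we are done by Ni's theorem \cite{Ni2} that slopes $r\ge4g+4$ characterize positive torus knots of genus $g$. Otherwise Section \ref{lam} applies to both knots.

The longitude of $K'$ represents $(c')^{\pm p}$ in $G$ and bounds a surface of genus $g$. By Proposition \ref{homotopy}, we may choose base paths so that $c'$ is a power of $c$. By Lemma \ref{simple}(iii) for $K'$, the element $c'$ fixes exactly one element of $C'$, whose stabilizer is $\langle c'\rangle$. Since $c$ commutes with $c'$, it lies in this stabilizer. So $\langle c\rangle=\langle c'\rangle$, and Proposition \ref{group} completes the proof of Theorem \ref{main}.

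For Theorem \ref{unique}, first homology gives $r'=\pm p/q'$ with $q'>0$. After mirroring $K'$ if necessary, we may assume that $r'>0$. By Proposition \ref{homology}, $q'=1$ and the homeomorphism preserves orientation. Theorem \ref{main} then shows that $K'=K$. \qed

\end{document}
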